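\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb R}
\def\SS{\mathbb S}
\def\H{\mathcal H}
\def\I{\mathcal I}
\def\V{\mathcal V}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\RR{\mathcal R}
\def\QQ{\mathcal Q}
\def\AC{\mathcal{AC}_\varepsilon}
\def\e{\varepsilon}
\def\a{\alpha}
\def\de{\delta}
\def\l{\lambda}
\def\s{\sigma}
\def\k{\kappa}
\def\om{\omega}
\def\vphi{\varphi}
\def\pa{\partial}
\def\Div{{\rm div}\,}
\def\Id{{\rm Id}}
\def\ci{c_{\rm iso}}
\def\nn{\mathbf n}
\def\ls{\lesssim}
\newcommand{\step}[1]{\medskip\noindent{\it #1}:}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Uniform convergence rates for the diffused VPMCF]{Uniform convergence rates for the diffused interface\\ volume-preserving mean curvature flow}
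\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, below the energy of two diffused balls, the diffused interface volume-preserving mean curvature flow converges exponentially to one diffused ball, with constants independent of the interface width. This was conjectured by Bonforte, Maggi and Restrepo. We also show that no assumption on the support of the initial datum is needed to exclude bubbling. In the sharp interface limit we obtain, in every dimension, the sharp quantitative Alexandrov inequality and the exponential convergence of flat flows below the perimeter of two balls.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview} Let $n\ge2$, $n'=n/(n-1)$, and let $W\in C^{2,1}[0,1]$ satisfy
\begin{equation}\label{W}
W(0)=W(1)=0\,,\quad W>0\mbox{ on }(0,1)\,,\quad W''(0),W''(1)>0\,,\quad\int_0^1\sqrt W=1\,.
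\end{equation}
Constants that depend only on $n$ and $W$ are called {\it universal}. With $\Phi(s)=\int_0^s\sqrt W$ and $V=\Phi^{n'}$, the energy and the volume of $u:\R^n\to[0,1]$ are
\[
\AC(u)=\int_{\R^n}\e\,|\nabla u|^2+\frac{W(u)}\e\,,\qquad\V(u)=\int_{\R^n}V(u)\,.
\]
We set $\Psi(\e,m)=\inf\{\AC(u):\V(u)=m\}$. For small $\e$, the minimizers of $\Psi(\e,1)$ are the translates $\tau_{x_0}[\zeta_\e]=\zeta_\e(\cdot-x_0)$ of one radial function, the {\bf diffused ball} \cite{MR}. Bonforte, Maggi and Restrepo \cite{BMR} introduced the {\bf diffused volume-preserving mean curvature flow} (diffused VPMCF)
\begin{equation}\label{DF}\tag{DF}
\e\,\pa_tu=-f_\e[u]\,,\qquad f_\e[u]=-2\,\e\,\Delta u+\frac{W'(u)}\e-\l_\e[u]\,V'(u)\,,
\end{equation}
where the number $\l_\e[u]$ makes $f_\e[u]$ orthogonal to $V'(u)$ in $L^2(\R^n)$.

Their main result, \cite[Theorem 1.1]{BMR}, concerns unit volume initial data $u_0$ that either satisfy $\AC(u_0)<2\,\Psi(\e,1/2)$ or have compact support. It gives convergence to a diffused ball with an error $C(\e,u_0)\,e^{-t/C(\e)}$, which carries no information as $\e\to0^+$. In \cite[Section 1.2]{BMR} they conjecture that the decay is independent of $\e$ when {\it both} assumptions hold. They also ask whether data with non-compact support can split into several drifting balls. Our main theorem addresses both questions.

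\begin{theorem}\label{thm flow}
If $n\ge2$ and $W$ satisfies \eqref{W}, then there are positive universal constants $\e_0$, $\nu_0$ and $C$ for which the following holds. Let $\e<\e_0$, let $u_0\in W^{2,p}(\R^n;[0,1])$ for all $p\ge2$, with $\V(u_0)=1$, and let $u$ solve \eqref{DF} with $u(0)=u_0$.

\medskip

\noindent{\bf (i):} If $\AC(u_0)\le2\,\Psi(\e,1/2)-\de$ for some $\de>0$, then there is $x_0\in\R^n$ such that, for all $t\ge0$,
\begin{equation}\label{main}
\AC(u(t))-\Psi(\e,1)+\int_{\R^n}\big|\Phi(u(t))-\Phi(\tau_{x_0}[\zeta_\e])\big|+\e\int_{\R^n}\big|u(t)-\tau_{x_0}[\zeta_\e]\big|^2\le C(\de)\,e^{-t/C}\,,
\end{equation}
where $C(\de)$ depends only on $n$, $W$ and $\de$.

\medskip

\noindent{\bf (ii):} If $\e\,\AC(u_0)<\nu_0$, or if $(W/V)'<0$ on $(0,1)$ and $u_0$ is arbitrary, then \eqref{main} holds with a constant $C(\e,u_0)$ in place of $C(\de)$, and with the same universal rate.

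\medskip

\noindent In both cases, $\|u(t)-\tau_{x_0}[\zeta_\e]\|_{W^{2,p}(\R^n)}\le C(\e,u_0,p)\,e^{-t/C}$ for all $p\ge2$ and $t\ge0$.
\end{theorem}

\begin{remark}[On the assumptions in (ii)]
The condition $(W/V)'<0$ holds whenever $\sqrt W$ is concave, since then $\Phi\,(\sqrt W)'\le W/2$. For the standard potential $W=36\,s^2(1-s)^2$, therefore, {\it every} initial datum converges to a single diffused ball at a universal rate. For general $W$ we exclude bubbling for every $\e$ and $u_0$ (Theorem \ref{thm no bubbling}). The bound on $\e\,\AC(u_0)$ only serves to identify the limit as $\zeta_\e$, and a bound of this kind plays the same role in the proof of \cite[Theorem 1.4]{BMR}.
\end{remark}

\begin{remark}[Data with non-compact support]
Restrepo \cite{Re} has excluded bubbling for a class of autonomous semilinear flows with a unique, non-degenerate ground state. He indicates, without giving the proof, that his method extends to \eqref{DF} if $W\in C^3$, $W'(s)\le W''(0)\,s$, $W'''(0)<0$, and $\e$ is small in terms of $\AC(u_0)$, with constants that degenerate as $\e\to0^+$. Our argument is different and uses neither uniqueness nor non-degeneracy.
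\end{remark}

\subsection{A uniform \L ojasiewicz inequality and its sharp interface limit} We denote the deficit and the Fisher information of $u$ by
\[
\D_\e(u)=\AC(u)-\Psi(\e,1)\,,\qquad\I_\e(u)=\frac1\e\int_{\R^n}f_\e[u]^2\,.
\]
Along the flow $(d/dt)\,\D_\e=-\I_\e$. Theorem \ref{thm flow}-(i) thus follows from a static inequality.

\begin{theorem}[Uniform \L ojasiewicz inequality]\label{thm loj}
There is a universal $\e_0>0$ such that, if $\e<\e_0$, $\de>0$, $u\in W^{2,2}(\R^n;[0,1])$, $\V(u)=1$ and $\AC(u)\le2\,\Psi(\e,1/2)-\de$, then
\[
\D_\e(u)\le C(\de)\,\I_\e(u)\,.
\]
\end{theorem}

The energy threshold is optimal. Indeed, two very distant diffused balls with volumes $1/2\pm\eta$ lie below it, and their Fisher information is as small as we wish when $\eta$ is small.

Since $C(\de)$ is independent of $\e$, we can let $\e\to0^+$. Let $\ci=n\,\om_n^{1/n}$ be the perimeter of the ball of unit volume, so that two disjoint balls of volume $1/2$ have perimeter $2^{1/n}\ci$. Flat flows are recalled in Section \ref{section sharp}.

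\begin{theorem}[Sharp interface limit]\label{thm sharp}
Let $n\ge2$, and let $E\subset\R^n$ be a bounded set with $|E|=1$ and $P(E)\le2^{1/n}\ci-\de$ for some $\de>0$.

\medskip

\noindent{\bf (i):} If $E$ is open with $C^2$-boundary, $H_E$ is its mean curvature, and $\overline H_E$ is the average of $H_E$, then
\[
P(E)-\ci\le C(n,\de)\int_{\pa E}|H_E-\overline H_E|^2\,d\H^{n-1}\,.
\]
{\bf (ii):} For every volume-preserving flat flow $\{E(t)\}_{t\ge0}$ starting from $E$ there is a ball $B$ such that $P(E(t))-\ci+|E(t)\Delta B|\le C(n,\de)\,e^{-t/C(n)}$ for all $t>0$.
\end{theorem}

\begin{remark}[Earlier results on the VPMCF]
Theorem \ref{thm sharp} is due to Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} when $n=2$, and to Julin, Morini, Oronzio and Spadaro \cite{JMOS} when $n=3$. These papers also prove Hausdorff convergence, which we do not discuss. In arbitrary dimension, sharp estimates of the type (i) were known for nearly spherical sets \cite{MPS} and, by work of Figalli and Zhang \cite{FZ}, for sets with small excess. Qualitative bubbling was known under $L^{n-1}$-control of the mean curvature \cite{JN}. Statement (ii) settles, for flat flows in every dimension, the conjecture recalled in \cite[Remark 1.1]{BMR}.
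\end{remark}

\subsection{Analysis of almost critical points} For $n\ge4$, an $L^2$-bound on the mean curvature gives no regularity, and interfaces may carry necks, thin films and multiple sheets. We replace regularity with two integral inequalities.

The first one (Lemma \ref{lemma modica}) is an $L^2$-form of Modica's gradient bound \cite{Mo}, valid in all dimensions. It takes the place of the discrepancy estimates of \cite{Ch,HT,RS}. The second one (Lemma \ref{lemma chord}) says that, when $\I_\e(u)$ is small, the normals at the two ends of most chords of a level set are mirror images of each other. It is an infinitesimal and quantitative form of Brock's continuous Steiner symmetrization \cite{Br}. Together with Allard's theorems \cite{Al}, these inequalities show that almost critical points below the threshold are almost minimizers.

Almost minimizers are studied through a relative energy, in the spirit of \cite{FLS}, built on the exact profile $\zeta_\e$. One inner variation controls all of this energy, except for flat sheets with reversed orientation. These are removed with Allard's constancy lemma. Finally, bubbling along the flow is excluded by moving planes with exponentially small errors, an idea that we take from F\"oldes and Pol\'a\v cik \cite{FP}.

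\subsection{Organization of the paper} Section \ref{section back} recalls known results and proves some elementary estimates. Sections \ref{section modica} and \ref{section chord} contain the two integral inequalities. Theorem \ref{thm loj} is proved in Sections \ref{section global} and \ref{section local}, Theorem \ref{thm flow} in Section \ref{section flow}, and Theorem \ref{thm sharp} in Section \ref{section sharp}.

\section{Background material}\label{section back}

\subsection{Conventions} The letters $C$ and $c$ denote positive universal constants, $A\ls B$ means $A\le C\,B$, and $\e_0$ may be decreased finitely many times. We set $R=\om_n^{-1/n}$, so that $\ci=n/R$. By \eqref{W}, the functions $W$, $\Phi\,(1-\Phi)$ and $s^2(1-s)^2$ are comparable, $V$ is comparable to $s^{2n'}$, $V''\in C^{0,1/(n-1)}$, and
\[
|W'|+V'\ls\sqrt W\,,\qquad|V''(s)|\ls s^{2/(n-1)}\,,\qquad|s-t|^2\ls|\Phi(s)-\Phi(t)|\,.
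\]
We fix $\a>0$ such that $W''\ge c$ on $[0,\a]\cup[1-\a,1]$ and $\Phi(\a)<1/2<\Phi(1-\a)$.

\subsection{Known results} We use the following facts from \cite[Theorems 1.1 and 3.1]{MR} and \cite[Section 2.2 and Theorem 1.5]{BMR}.

\medskip

\noindent{\bf Theorem $\Psi$.} {\it There are universal $\e_1,\nu_0>0$ such that:

\noindent{\bf (i):} $\Psi(\e,\cdot)$ is concave, and $\Psi(\e,m)>2\,\ci\,m^{1/n'}$, with equality in the limit $\e\to0^+$. On $\{\e<\e_1m^{1/n}\}$, $\Psi$ is continuous and strictly concave in $m$, and its minimizers are the translates of a radial, strictly decreasing $\zeta_{\e,m}$, whose multiplier $\Lambda_{\e,m}=\l_\e[\zeta_{\e,m}]$ is strictly decreasing in $m$. As $\e\to0^+$, $\Lambda_\e=\Lambda_{\e,1}\to2(n-1)/R$, and $\zeta_\e=\zeta_{\e,1}\to1_{B_R}$ locally uniformly away from $\pa B_R$.

\noindent{\bf (ii):} If $U\in C^2(\R^n;[0,1])$ is non-zero, vanishes at infinity, and solves
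\begin{equation}\label{CMC}
2\,\e^2\,\Delta U=W'(U)-\e\,\ell\,V'(U)
\end{equation}
with $0<\e\,\ell<\nu_0$, then $U$ is a translate of some $\zeta_{\e,m}$ with $\e<\e_1m^{1/n}$ and $\ell=\Lambda_{\e,m}$.

\noindent{\bf (iii):} If $\e<\e_1$ and $\V(u)=1$, then $\inf_{x_0}\int|\Phi(u)-\Phi(\tau_{x_0}[\zeta_\e])|^{n'}\ls\D_\e(u)^{1/2}$.

\noindent{\bf (iv):} If $\e<\e_1$ and $\vphi\in W^{1,2}(\R^n)$ is $L^2$-orthogonal to $V'(\zeta_\e)$ and $\nabla\zeta_\e$, then}
\[
\QQ(\vphi):=\int2\,\e\,|\nabla\vphi|^2+\Big(\frac{W''(\zeta_\e)}\e-\Lambda_\e V''(\zeta_\e)\Big)\vphi^2\ge c\,\e\int\vphi^2\,.
\]

Solutions $U\in W^{2,2}(\R^n;[0,1])$ of \eqref{CMC} satisfy the Pohozaev identity
\begin{equation}\label{poho}
n\,\ell\,\V(U)=n\,\AC(U)-2\,\e\int|\nabla U|^2\,.
\end{equation}
On the flow we use \cite[Theorems 1.2 and 1.3]{BMR}.

\medskip

\noindent{\bf Theorem DF.} {\it Let $\e>0$, and let $u_0\in W^{2,p}(\R^n;[0,1])$ for all $p\ge2$, with $\V(u_0)=1$.

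\noindent{\bf (i):} \eqref{DF} has a unique global solution. It satisfies $\V(u(t))=1$, $(d/dt)\,\AC(u(t))=-\I_\e(u(t))$, and $\I_\e(u(t))\to0$ as $t\to\infty$. For all $p\ge2$, $\l_\e[u(t)]$ and $\|u(t)\|_{W^{2,p}}$ are bounded for $t>0$, and $\|u(t)\|_{W^{3,p}}+\|\pa_tu(t)\|_{W^{2,p}}$ is bounded for $t\ge1$.

\noindent{\bf (ii):} Every $t_j\to\infty$ has a subsequence along which $\l_\e[u(t_j)]\to\ell>0$ and $u(t_j)-\sum_{i=1}^M\tau_{x_j^i}[U_i]\to0$ in $W^{1,2}(\R^n)$ and uniformly. Here $|x_j^i-x_j^k|\to\infty$ for $i\ne k$, and the $U_i$ are non-zero radially decreasing solutions of \eqref{CMC} with $\sum_i\V(U_i)=1$.}

\subsection{Admissible functions} We call $u$ {\bf admissible} if $\e<\e_0$,
\[
\V(u)=1\,,\qquad\AC(u)\le4\,\ci\,,\qquad\I_\e(u)\le1\,,
\]
$u\in C^\infty(\R^n;(0,1))$, and $u=a\,e^{-b|x-x_0|}$ outside a compact set for some $a>0$, $b\in(1/2,2)$ and $x_0\in\R^n$. The functionals $\AC$, $\V$ and $\I_\e$ are continuous in $W^{2,2}$, and the volume can be adjusted by a dilation. Moreover, $2\,\Psi(\e,1/2)<3\,\ci$ for $\e<\e_0$. Hence it suffices to prove Theorem \ref{thm loj} for admissible functions.

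Given such a $u$, we write $f$, $\l$, $\I$ for $f_\e[u]$, $\l_\e[u]$, $\I_\e(u)$, and we set
\[
p=\e\,\nabla u\,,\quad e=\frac{|p|^2+W(u)}\e\,,\quad\mu=e\,dx\,,\quad\M=\{\a\le u\le1-\a\}\,,\quad T=e\,\Id-\frac2\e\,p\otimes p\,.
\]
We have $2\,|\nabla\Phi(u)|\le e$ and
\begin{equation}\label{divT}
\Div T=(f+\l\,V'(u))\,\nabla u\,.
\end{equation}

\begin{lemma}\label{lemma basic}
If $u$ is admissible, $\chi:\R^n\to[0,1]$ is Lipschitz, and $0<\s<\a$, then $|\l|\ls1$ and
\begin{gather}
\int\chi^2\,d\mu\ls\int_\M\chi^2\,d\mu+\e^2\,\I+\e^2\int|\nabla\chi|^2\,d\mu\,,\label{tail}\\
\mu\big(\{u\le\s\}\cup\{u\ge1-\s\}\big)+\int\min\{u,\s\}^2\ls\s+\e^2\,\I\,.\label{deep}
\end{gather}
\end{lemma}

\begin{proof}
On each unit cube $Q$, the Sobolev inequality gives
\begin{equation}\label{cube}
\int_QV(u)\ls\Big(\int_QV(u)\Big)^{1/n}\int_Q\Phi(u)+|\nabla\Phi(u)|\,.
\end{equation}
Since $\Phi\ls V+W$, summing over a partition into cubes gives a cube $Q$, say centered at $0$, with $\int_QV(u)\ge c$. The field $X=x/\sqrt{1+|x|^2}$ has positive divergence. Testing \eqref{divT} with it yields $c\,|\l|\le|\l|\int V(u)\,\Div X\ls1$.

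Multiplying the definition of $f$ by $\chi^2\,W'(u)$ we find
\[
\int\chi^2\,\frac{2\,W''(u)\,|p|^2+W'(u)^2}\e=\int\chi^2(f+\l V'(u))\,W'(u)-4\,\chi\,W'(u)\,p\cdot\nabla\chi\,.
\]
The fraction is at least $c\,e$ outside $\M$ and at least $-C\,e$ on $\M$. Young's inequality now gives \eqref{tail}.

For \eqref{deep} we multiply instead by $\psi(u)$, where $\psi(s)=\min\{s,\s\}$ on $[0,\a]$, $\psi(s)=-\min\{1-s,\s\}$ on $[1-\a,1]$, and $\psi$ is affine in between. Outside $\M$ we have $\psi'\ge0$ and $\psi\,(W'-\e\l V')\ge c\,\psi^2$. The set $\M$ contributes ${\rm O}(\s)$, and $|f\psi|\le(c/2)\,\psi^2/\e+C\,\e f^2$.
\end{proof}

\section{An integral Modica inequality and density estimates}\label{section modica}

We set $\k=\sqrt\e$, $\widehat W=W+\k\,\Phi\,(1-\Phi)$, and $\xi=|p|^2-\widehat W(u)$. If $u$ is admissible, then $\xi_+$ has compact support.

\begin{lemma}\label{lemma modica}
If $u$ is admissible, then
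\begin{equation}\label{modica}
\frac1\e\int\frac{\xi_+^2}{W(u)}\ls\e^2\,\big(\I+\mu(\{\xi>0\})\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
We work in the variable $x/\e$, in which $\nabla u=p$ and
\[
2\,\Delta u=\widehat W'(u)-m(u)-g\,,\qquad m=\k\,(1-2\Phi)\sqrt{\widehat W}\,.
\]
Here $g=\e f+\e\l V'+\k(1-2\Phi)(\sqrt W-\sqrt{\widehat W})$, so that $|g|\ls\e|f|+\e\sqrt{W(u)}$. We set $S=|\nabla u|^2=\widehat W+\xi$. All integrals in this proof are taken over $\{\xi>0\}$, and we let
\[
A=\int\frac{|\nabla\xi|^2}S\,,\qquad B=\int\frac{\xi^2}{\widehat W}\,.
\]
It is enough to prove that $B\ls\int g^2$.

\step{Step one} We show that $A\ls\int g^2+\k B$. Since $2\,\nabla^2u\,\nabla u=\nabla\xi+\widehat W'\nabla u$, we have $|\nabla^2u|^2\ge|\nabla\xi+\widehat W'\nabla u|^2/4S$, and therefore
\begin{align*}
\Delta\xi&=2\,|\nabla^2u|^2-\frac{(\widehat W')^2}2-\nabla u\cdot\nabla(m+g)+\frac{\widehat W'\,(m+g)}2\\
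&\ge\frac{|\nabla\xi|^2}{2S}+\frac{\widehat W'\,\nabla u\cdot\nabla\xi}S-C\k\,\xi-\nabla u\cdot\nabla g+\frac{\widehat W'g}2\qquad\mbox{on }\{\xi>0\}\,.
\end{align*}
In the second line we have used that $1-2\Phi$ is decreasing, which gives
\[
-m'S+\frac{\widehat W'm}2\ge-\k\,(1-2\Phi)\,\big(\sqrt{\widehat W}\big)'\,\xi\,.
\]
We multiply by $\xi_+/S$ and integrate by parts. As $\nabla(\xi/S)=(\widehat W\,\nabla\xi-\xi\,\widehat W'\nabla u)/S^2$, all the terms containing $\widehat W'$ cancel, and we are left with
\[
\int\Big(\widehat W+\frac\xi2\Big)\frac{|\nabla\xi|^2}{S^2}\le C\k B-\int g\,\Big\{\frac{\widehat W\,\nabla u\cdot\nabla\xi}{S^2}-\frac{\xi\,(m+g)}{2S}\Big\}\,.
\]
The left-hand side is at least $A/2$, and we conclude by Young's inequality.

\step{Step two} We show that $B\ls\int g^2+A$. Let $Z(s)=\sinh(L(s-1/2))/(s(1-s))$. We have $Z\,\widehat W'\le0$ outside $[\a,1-\a]$, and $|\widehat W'|/\widehat W\ls1$ on $[\a,1-\a]$. Hence, for a large universal $L$,
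\[
Z'-\frac{(Z\,\widehat W')_+}{2\,\widehat W}\ge\frac c{\widehat W}\,,\qquad Z^2\ls\frac1{\widehat W}\,.
\]
Integrating the divergence of $Z(u)\,\xi_+^2\,\nabla u/S$ we obtain
\[
c\,B\le\int\xi^2\Big(Z'-\frac{Z\,\widehat W'}{2S}\Big)=\int Z\,\xi\,\Big\{\frac{\xi\,(m+g)}{2S}+\Big(\frac\xi S-2\Big)\frac{\nabla\xi\cdot\nabla u}S\Big\}\ls\k B+B^{1/2}\Big(A+\int g^2\Big)^{1/2}.
\]
For $\e_0$ small, the two steps together give $B\ls\int g^2$.
\end{proof}

Let $\beta=f^2/\e+\e^{-3/2}\,\xi_+^2/W(u)$. We say that $x\in\M$ is {\bf good} if $\int_{B_r(x)}\beta\le\mu(B_r(x))$ for all $r\in(0,1]$. By the Besicovitch covering theorem and \eqref{modica},
\begin{equation}\label{bad}
\mu(\{x\in\M:x\mbox{ is not good}\})\ls\I+\e^{3/2}\,\mu(\{\xi>0\})\,.
\end{equation}

\begin{lemma}\label{lemma density}
If $u$ is admissible, $x$ is good, and $\e\le s\le r\le1$, then
\begin{equation}\label{mono}
\frac{\mu(B_r(x))}{r^{n-1}}\ge e^{-Cr}\,\e^{C\e^{1/4}}\,\frac{\mu(B_s(x))}{s^{n-1}}\,,\qquad c\le\frac{\mu(B_r(x))}{r^{n-1}}\le C\,.
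\end{equation}
Moreover, $\fint_{B_r(x)}|u-u(x)|\ls r/\e$ for all $r\le1$.
\end{lemma}

\begin{proof}
Set $m(r)=\mu(B_r(x))$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{disc}
\int_{B_r(x)}\frac{|p|^2-W(u)}\e\ls\e^{1/4}\,m(r)\,,\qquad\int_{B_r(x)}|\Div T|\ls m(r)\,.
\end{equation}
We have ${\rm tr}\,T=(n-1)\,e-(|p|^2-W(u))/\e$ and $T\le e\,\Id$. Testing \eqref{divT} with $y\mapsto y-x$ on $B_r(x)$ thus gives $(n-1-C\e^{1/4})\,m\le r\,m'+C\,r\,m$. This implies the first inequality and the upper bound in \eqref{mono}.

By \eqref{disc} we also have $\fint_{B_r(x)}|p|^2\ls1$ for all $r\le1$. The last assertion follows by the Poincar\'e inequality on dyadic balls. It implies that $W(u)\ge c$ on half of $B_{c\e}(x)$, so that $m(\e)\ge c\,\e^{n-1}$. This gives the lower bound in \eqref{mono}.
\end{proof}

\section{Reflection symmetry of chords}\label{section chord}

Let $u$ be admissible and set $\nu=-\nabla u/|\nabla u|$. For $v\in\R^n\setminus\{0\}$, let $R_v$ be the reflection across $v^\perp$. Fix $v\in\SS^{n-1}$. For every $y\in v^\perp$ and a.e.\ $s\in(0,1)$, the set $\{u>s\}\cap(y+\R v)$ is a finite union of segments $(a,b)$ with $\pa_vu(a)>0>\pa_vu(b)$, which we call {\bf chords}. We define a measure $\pi$ on $\R^n\times\R^n$ by
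\[
\int\psi\,d\pi=\int_{v^\perp}dy\int_0^1\sqrt{W(s)}\,\sum_{(a,b)}\psi(a,b)\,ds\,.
\]
By the area formula, the marginals of $\pi$ are $(\pa_v\Phi(u))_+\,dx$ and $(\pa_v\Phi(u))_-\,dx$. By the layer-cake formula,
\begin{equation}\label{cake}
\int\Big(\int_{(a,b)}\psi\,d\H^1\Big)\,d\pi=\int_{\R^n}\psi\,\Phi(u)\,.
\end{equation}

\begin{lemma}\label{lemma chord}
If $u$ is admissible, then $\displaystyle\int\frac{|\nu(a)-R_v\,\nu(b)|}{1+|a|+|b|}\,d\pi\ls\I^{1/4}$.
\end{lemma}

\begin{proof}
For a chord $I=(a,b)$ we set $c_I=(a+b)\cdot v/2$, $\gamma_a=\pa_vu(a)$ and $\gamma_b=-\pa_vu(b)$. Let $\chi=\arctan$. Almost every $x$ with $\pa_vu(x)\ne0$ is an endpoint of exactly one chord $I$, and we set $\vphi(x)=\chi(c_I)\,\pa_vu(x)$. We let $\vphi=0$ elsewhere. Then
\[
\int\vphi\,\psi=\iint\sum_I\chi(c_I)\,(\psi(a)-\psi(b))\,dy\,ds\,.
\]
In particular $\vphi$ is orthogonal to $u$, $W'(u)$ and $V'(u)$, so that $2\,\e\int\vphi\,\Delta u=-\int\vphi\,f\ls\I^{1/2}$. We claim that
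\begin{equation}\label{steiner}
\int\vphi\,\Delta u\ge\frac14\iint\sum_I\chi'(c_I)\Big(\frac1{\gamma_a}+\frac1{\gamma_b}\Big)|\nabla u(a)-R_v\nabla u(b)|^2\,dy\,ds\,.
\end{equation}
The lemma follows from \eqref{steiner} by the Cauchy--Schwarz inequality, because
\[
|\nu(a)-R_v\nu(b)|\le\frac{2\,|\nabla u(a)-R_v\nabla u(b)|}{\gamma_a}\,,\qquad\iint\sum_I\frac{W(s)}{\e\,\gamma_a}\,dy\,ds\le\AC(u)\,.
\]

Let $k_t$ be the kernel of $e^{t\Delta}$. Since $\int\vphi\,u=0$, we have $\int\vphi\,\Delta u=\lim_{t\to0^+}t^{-1}\int\vphi\,(k_t\star u)$. For two chords $I$ and $J$ let
\[
A(I,J)=-\int_I\int_J\pa_vk_t(x-x')\,d\H^1_{x'}\,d\H^1_x\,.
\]
This quantity is antisymmetric. It has the sign of $c_I-c_J$, because convolutions of even unimodal functions on $\R$ are even and unimodal. Writing $u$ by the layer-cake formula, we find
\[
\int\vphi\,(k_t\star u)=\frac12\int\sum_{I,J}\big(\chi(c_I)-\chi(c_J)\big)\,A(I,J)\,dy\,ds\,dy'\,ds'\,,
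\]
where every term is non-negative.

Fix $(y,s,I)$ and substitute $(y',s')=(y,s)+\sqrt t\,(\eta,\varsigma)$. We keep only the chord $J$ obtained from $I$ by the implicit function theorem. Let $P_a$ and $P_b$ be the projections of $\nabla u(a)$ and $\nabla u(b)$ on $v^\perp$, and set $z_a=(\varsigma-P_a\cdot\eta)/\gamma_a$ and $z_b=(\varsigma-P_b\cdot\eta)/\gamma_b$. To first order, the endpoints of $J$ are displaced along $v$ by $\sqrt t\,z_a$ and $-\sqrt t\,z_b$. Thus, as $t\to0^+$,
\[
\frac{c_I-c_J}{\sqrt t}\to\frac{z_b-z_a}2\,,\qquad t^{(n-1)/2}A(I,J)\to\int_{z_a}^{z_b}k_1(\eta,z)\,dz\,.
\]
By Fatou's lemma, the chord $I$ contributes to the limit at least
\[
\frac{\chi'(c_I)}4\iint k_1(\eta,z)\,d\eta\,dz\int_{\{\varsigma\,:\,z\text{ is between }z_a\text{ and }z_b\}}|z_b-z_a|\,d\varsigma\,.
\]
In the inner integral, $\varsigma$ runs between $\varsigma_a=\gamma_az+P_a\cdot\eta$ and $\varsigma_b=\gamma_bz+P_b\cdot\eta$, and $|z_b-z_a|=|\varsigma-\varsigma_a|/\gamma_a+|\varsigma-\varsigma_b|/\gamma_b$. Its value is therefore $(\gamma_a^{-1}+\gamma_b^{-1})(\varsigma_a-\varsigma_b)^2/2$. Since $\iint k_1\,(\varsigma_a-\varsigma_b)^2=2\,|\nabla u(a)-R_v\nabla u(b)|^2$, we obtain \eqref{steiner}.
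\end{proof}

\section{Almost critical points below the energy of two balls}\label{section global}

\begin{theorem}\label{thm global}
Let $\de>0$ and $\e_j<\e_0$. If $u_j$ is admissible for $\e_j$, $\mathcal{AC}_{\e_j}(u_j)\le2\,\Psi(\e_j,1/2)-\de$, and $\I_{\e_j}(u_j)\to0$, then $\D_{\e_j}(u_j)\to0$.
\end{theorem}

\begin{proof}
We pass to subsequences freely, and assume that $\e_j\to\e$, $\l_j\to\l$ and $\mathcal{AC}_{\e_j}(u_j)\to\mathcal E$.

\step{Step one, the case $\e>0$} Here $u_j$ is bounded in $W^{2,2}$. Every non-zero weak limit of translates of $u_j$ solves \eqref{CMC} with $\ell=\l$. We have $\l>0$ by \eqref{poho}, and $\e\l<\nu_0$ by Lemma \ref{lemma basic} if $\e_0$ is small. So every such limit is a translate of $\zeta_{\e,m}$, where $m$ is determined by $\l$.

As long as the limits found along mutually diverging translations have total volume less than $1$, inequality \eqref{cube}, summed over the cubes far from their centers, produces another one. Hence $m=1/M$ for an integer $M$, and $M\,\Psi(\e,1/M)\le\mathcal E<2\,\Psi(\e,1/2)$. By concavity $M=1$, so $u_j\to\zeta_\e$ in $L^{2n'}$ after translations.

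We subtract the equations for $u_j$ and $\zeta_\e$ and test with $u_j-\zeta_\e$. Since $W-\e\l V$ is uniformly convex on $[0,\a]$, and $\{\max\{u_j,\zeta_\e\}>\a\}$ has bounded measure, we get $u_j\to\zeta_\e$ in $W^{1,2}$. This settles the case $\e>0$. From now on $\e_j\to0$, so that
\begin{equation}\label{thr}
\mathcal E<2^{1/n}\,2\,\ci\,,
\end{equation}
and we have to prove that $\mathcal E=2\,\ci$.

\step{Step two, splitting into clusters} By \eqref{mono}, the good points of $u_j$ are covered by a bounded number of balls of radius $2$. By \eqref{bad} and \eqref{tail}, there are $L>0$ and finitely many mutually diverging sequences $x_j^k$ such that $\mu_j(\R^n\setminus\bigcup_kB_L(x_j^k))\to0$.

After translating by $x_j^k$, we have $\mu_j\rightharpoonup\mu^k$ and $u_j\to1_{E^k}$ in $L^1_{\rm loc}$, with $2\,|D1_{E^k}|\le\mu^k$. The measure $\mu^k$ is supported in $\overline B_L$ and $|E^k|\le1$, so $E^k\subset B_L$. By the Sobolev inequality applied to a cut-off of $\Phi(u_j)$, no volume is left outside the clusters. Thus
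\[
\sum_k|E^k|=1\,,\qquad\sum_k\mu^k(\R^n)=\mathcal E\,.
\]
In steps three to five we fix $k$, drop it from the notation, and let $\Sigma={\rm spt}\,\mu$.

\step{Step three, the limit varifold} We prove that $\mu=\vartheta\,\H^{n-1}\llcorner\Sigma$, with $\Sigma$ rectifiable and $\vartheta\ge2$.

By \eqref{tail}, $\mu_j\llcorner\M_j$ does not vanish in the limit near any $x\in\Sigma$. By \eqref{bad}, $x$ is then a limit of good points, and \eqref{mono} gives $c\le\mu(B_r(x))/r^{n-1}\le C$ for $r\le1/2$. By \eqref{modica}, $(|p_j|^2-W(u_j))_+/\e_j\to0$ in $L^1$. Hence $p_j\otimes p_j/\e_j\rightharpoonup\Pi\,\mu$, with $\Pi\ge0$ and ${\rm tr}\,\Pi\le1/2$. By \eqref{divT},
\begin{equation}\label{fv}
\int(\Id-2\,\Pi):\nabla X\,d\mu=\l\int_E\Div X\,,\qquad\forall X\in C^1_c(\R^n;\R^n)\,.
\end{equation}

We now blow up as in \cite{AS}. At a Lebesgue point $x$ of $\Pi$, a limit $\mu_x$ of the $(n-1)$-dimensional rescalings of $\mu$ satisfies $\Div((\Id-2\Pi(x))\,\mu_x)=0$. By the density bounds, $\mu_x$ is not a multiple of the Lebesgue measure. So $\Id-2\Pi(x)$ is singular, which forces $\Pi=\nn\otimes\nn/2$ for a Borel unit vector field $\nn$. Then \eqref{fv} is the first variation of a varifold with bounded mean curvature and positive density. By Allard's rectifiability theorem \cite{Al}, $\mu=\vartheta\,\H^{n-1}\llcorner\Sigma$, where $\Sigma$ is rectifiable with normal $\nn$.

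Since ${\rm tr}\,\Pi=1/2$, the discrepancy $(|p_j|^2-W(u_j))/\e_j$ converges weakly to zero. Its positive part vanishes in the limit, so it converges to zero in $L^1$. Rank one projections are extreme points among non-negative matrices of unit trace, and therefore
\begin{equation}\label{strong}
2\int\psi(x,\nu_j\otimes\nu_j)\,|\nabla\Phi(u_j)|\,dx\to\int\psi(x,\nn\otimes\nn)\,d\mu\,,\qquad\forall\psi\in C_c^0\,.
\end{equation}

By the Besicovitch theorem again, every $x\in\Sigma$ is a limit of good points $x_j$ such that $\int_{B_r(x_j)}||p_j|^2-W(u_j)|/\e_j\le{\rm o}(1)\,\mu_j(B_r(x_j))$ for all $r\le1$. By Lemma \ref{lemma density} and the definition of good point, $u_j(x_j+\e_j\,\cdot)$ converges in $W^{1,2}_{\rm loc}$ to a function $U$ with
\[
2\,\Delta U=W'(U)\,,\qquad|\nabla U|^2=W(U)\,,\qquad\a\le U(0)\le1-\a\,.
\]
Then $0<U<1$, and $\int_{1/2}^UW^{-1/2}$ is harmonic with unit gradient, hence affine. So $U$ is a planar transition, whose energy in $B_s$ is $(2+{\rm o}(1))\,\om_{n-1}s^{n-1}$ as $s\to\infty$. The first inequality in \eqref{mono} now gives $\vartheta(x)\ge2$.

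\step{Step four, multiplicity one on $\pa^*E$} Fix $v\in\SS^{n-1}$ with $\mu(\{\nn=\pm v\})=0$. This excludes only countably many directions. Let $\pi$ be a limit of the chord measures $\pi_j$ of $u_j$. By \eqref{cake}, the chords that cross $B_{L+2}\setminus B_{L+1}$ have vanishing total mass, so no mass is lost in the limit. By \eqref{strong}, the marginals of $\pi$ satisfy
\begin{equation}\label{marg}
\pi^1+\pi^2=\frac{|\nn\cdot v|}2\,\mu\,,\qquad\pi^2-\pi^1=(\nu_E\cdot v)\,\H^{n-1}\llcorner\pa^*E\,.
\end{equation}
Lift $\pi_j$ by the normals at the two endpoints and pass to the limit. Lemma \ref{lemma chord} and \eqref{strong} then show that
\begin{equation}\label{mirror}
b-a\in[0,\infty)\,v\,,\qquad\nn(b)=\pm R_v\,\nn(a)\,,\qquad\mbox{for $\pi$-a.e.\ }(a,b)\,.
\end{equation}
If $a=b$, then \eqref{mirror} forces $\nn(a)=\pm v$ or $\nn(a)\cdot v=0$. Both events are $\pi^1$-negligible, so $a\ne b$ for $\pi$-a.e.\ $(a,b)$.

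By \eqref{cake}, $\pi$-a.e.\ segment $(a,b)$ is contained in $E$ up to an $\H^1$-null set. At $\H^{n-1}$-a.e.\ $x\in\pa^*E$ with $\nu_E(x)\cdot v>0$, the line through $x$ with direction $v$ leaves $E$ at $x$. Hence $\pi^1$ does not charge these points, and \eqref{marg} gives $\vartheta=2$ there. Varying $v$, we conclude that $\vartheta=2$ $\H^{n-1}$-a.e.\ on $\pa^*E$.

\step{Step five, spheres} The varifold $\mu/2$ has bounded mean curvature and density at least $1$, with equality a.e.\ on $\pa^*E$. By Allard's regularity theorem \cite{Al}, near a.e.\ point of $\pa^*E$ the set $\Sigma$ is a $C^{1,1/2}$-hypersurface $S$, with $E$ lying on one side of it. By \eqref{fv}, $S$ has constant mean curvature $\l/2$, and so it is smooth.

For $x\in S$ and $x'\in\Sigma$ with $(x'-x)\cdot\nu_E(x)<0$, let $\rho(x,x')$ be the radius of the sphere through $x'$ that is tangent to $S$ at $x$. Call the pair $(x,x')$ {\it symmetric} if $\nu_E(x)=\pm R_{x-x'}\,\nn(x')$.

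For fixed $x'$, the field $y\mapsto R_{y-x'}\,\nn(x')$ is smooth away from $x'$. It is the unit normal to the family of spheres that pass through $x'$ with normal $\nn(x')$. Two smooth maps on $S$ have the same differential a.e.\ on the set where they coincide. Thus, for a.e.\ $x$ such that $(x,x')$ is symmetric, $S$ has at $x$ the same second fundamental form as the sphere of this family through $x$. That is,
\begin{equation}\label{radius}
\rho(x,x')=\rho_*:=\frac{2\,(n-1)}\l\,.
\end{equation}
By Fubini's theorem, for a.e.\ $x\in S$, \eqref{radius} holds for all $x'$ symmetric to $x$ outside an $\H^{n-1}$-null set. Such a set is seen from $x$ in a null set of directions.

On the other hand, by \eqref{marg} and \eqref{mirror}, for a.e.\ $x\in S$ and a.e.\ $v$ with $\nu_E(x)\cdot v<0$, the ray $x+(0,\infty)\,v$ contains a point $x'\in\Sigma$ such that $(x,x')$ is symmetric. Since $\Sigma$ is closed, we conclude that {\it for a.e.\ $x\in\pa^*E$, $\Sigma$ contains a whole sphere of radius $\rho_*$ passing through $x$}.

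\step{Conclusion} Taking $X=x$ on $\overline B_L$ in \eqref{fv} and summing over the clusters, we get $(n-1)\,\mathcal E=n\,\l$, that is, $\rho_*=2n/\mathcal E$. By \eqref{thr}, $\om_n\rho_*^n>1/2$. Since $\vartheta\ge2$, each of the spheres found in step five carries a mass of at least
\[
2\,n\,\om_n\,\rho_*^{n-1}=\mathcal E\,\om_n\,\rho_*^n>\mathcal E/2\,.
\]
Hence there is only one such sphere among all the clusters. It follows that only one $E^k$ is non-empty, and that it is a ball of radius $\rho_*$ and unit volume. So $\rho_*=R$ and $\mathcal E=2\,\ci$.
\end{proof}

\section{Analysis near the diffused ball (Proof of Theorem \ref{thm loj})}\label{section local}

In this section $\zeta=\zeta_\e$, $\Lambda=\Lambda_\e$, $F=W-\e\Lambda V$, $\D=\D_\e(u)$, and $K=300\,n$. We prove two estimates.

\begin{lemma}\label{lemma linear}
If $u$ is admissible and $\D\le\e^K$, then $\D\ls\I$.
\end{lemma}

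\begin{theorem}\label{thm local}
There is a universal $\eta_0>0$ such that, if $u$ is admissible and $\D+\I\le\eta_0$, then $\D\ls\I+\e^{2K}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm loj}]
By Theorem \ref{thm global} there is $c(\de)>0$ such that $\I\le c(\de)$ implies $\D+\I\le\eta_0$. If $\I>c(\de)$ there is nothing to prove, since $\D\le4\,\ci$. Otherwise Theorem \ref{thm local} applies. It gives $\D\ls\I$ if $\I\ge\e^{2K}$. If $\I<\e^{2K}$ it gives $\D\le\e^K$, and we conclude by Lemma \ref{lemma linear}.
\end{proof}

\subsection{The linear regime}

\begin{proof}[Proof of Lemma \ref{lemma linear}]
By Theorem $\Psi$-(iii) we can assume that $\|u-\zeta\|_{L^{2n'}}\ls\e^{K/8}$. If $a$ maximizes $\int u\,\tau_a[\zeta]$, then
\[
\|\tau_a[\zeta]-\zeta\|_{L^2}^2\le2\int(u-\zeta)\,(\tau_a[\zeta]-\zeta)\ls\e^{K/8}\,.
\]
So, after a further translation, $\vphi=u-\zeta$ is orthogonal to $\nabla\zeta$, and $t=\|\vphi\|_{L^{2n'}}\ls\e^{K/32}$.

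Let $\gamma=1/(n-1)$, so that $t^\gamma\ls\e^9$, and write $\|\vphi\|$ for the $W^{1,2}$-norm. By the H\"older and Sobolev inequalities, and since $\V(u)=\V(\zeta)$,
\[
\int|\vphi|^{2+\gamma}\ls t^\gamma\|\vphi\|^2\,,\qquad\Big|\int V'(\zeta)\,\vphi\Big|+\Big|\int V'(u)\,\vphi\Big|\ls\int(u+\zeta)^{2\gamma}\vphi^2\ls t^2\ls t\,\|\vphi\|\,.
\]
We have $\int V'(\zeta)^2\ge c\,\e$ and $\|V'(\zeta)\|\ls\e^{-1/2}$. We apply Theorem $\Psi$-(iv) to the projection of $\vphi$ on $V'(\zeta)^\perp$, and combine it with the trivial bound $\QQ(\psi)\ge2\e\int|\nabla\psi|^2-(C/\e)\int\psi^2$. This gives
\[
\e\,\|\vphi\|_{L^2}^2+\e^3\,\|\vphi\|^2\ls\QQ(\vphi)\,.
\]
Next, $-2\e\Delta\vphi+(F'(u)-F'(\zeta))/\e=f+(\l-\Lambda)\,V'(u)$. Testing with $V'(\zeta)$ gives $|\l-\Lambda|\ls\e^{-2}(\|f\|_{L^2}+\|\vphi\|)$. Testing with $\vphi$ then gives
\[
\QQ(\vphi)\le\|f\|_{L^2}\,\|\vphi\|_{L^2}+C\,\e^6\,\big(\|\vphi\|^2+\|f\|_{L^2}^2\big)\,.
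\]
Thus $\QQ(\vphi)\ls\|f\|_{L^2}^2/\e=\I$. Finally, by Taylor's formula, $\D=\QQ(\vphi)/2+{\rm O}(\e^8\|\vphi\|^2)\le\QQ(\vphi)$.
\end{proof}

\subsection{The relative energy} Set $\s=\e^{4K}$, $r=|x|$, $\hat x=x/r$, and $A_d=\{|r-R|<d\}$. Subscripts $r$ and $\tau$ denote the radial and tangential components of a vector.

For $0<s<\zeta(0)$, let $\rho(s)$ be the radius at which $\zeta=s$, and let $G(s)=-\e\,\zeta'(\rho(s))$. By Theorem $\Psi$-(i) and the comparison principle, for every $d>0$ and small $\e$,
\begin{equation}\label{decay}
|\zeta-1_{B_R}|+\e\,|\nabla\zeta|\le e^{-c(d)(1+r)/\e}\qquad\mbox{outside }A_d\,.
\end{equation}
In particular $\rho\to R$ uniformly on $[\s,1-\s]$ as $\e\to0^+$. The equation for $\zeta$ reads $(G^2)'=F'+2(n-1)\,\e\,G/\rho$. We integrate it from $s=0$ when $s\le1/2$, and from $s=\zeta(R/2)$ when $s\ge1/2$. This gives first $G\ls\sqrt W$, and then $G^2=(1+{\rm O}(\e))\,W$, on $[\s,1-\s]$.

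We now redefine $\rho$ and $G$ on $[0,\s]$ and $[1-\s,1]$. We extend them continuously, $\rho$ by constants and $G$ by constant multiples of $\sqrt W$. Then, on $[0,1]$,
\begin{equation}\label{G}
G^2=(1+{\rm O}(\e))\,W\,,\qquad|G'|\ls1\,,\qquad(G^2)'=F'+2(n-1)\,\e\,\frac G\rho+\e\,\mathfrak e\,,
\end{equation}
where $\mathfrak e=0$ on $(\s,1-\s)$ and $|\mathfrak e|\ls\sqrt W$. Let $\Gamma(s)=\int_0^sG$. Given an admissible $u$, we define
\[
w=p+G(u)\,\hat x\,,\qquad H=\rho(u)-r\,,\qquad\RR=\int\frac{|w|^2}\e\,,\qquad\mathcal L=\int\min\{H^2,1\}\,d\mu\,.
\]
We have $\nabla H=-w/G(u)$ on $\{\s<u<1-\s\}$, and $\nabla H=-\hat x$ a.e.\ elsewhere. Moreover,
\begin{equation}\label{square}
(1+{\rm O}(\e))\,e=\frac{|p|^2+G(u)^2}\e=\frac{|w|^2}\e-2\,\pa_r\Gamma(u)\,.
\end{equation}
Integrating by parts, we find $\AC(u)-\Lambda\V(u)=\RR+\int\Theta(r,u)\,dx$, where
\[
\Theta(r,s)=\frac{2(n-1)\,\Gamma(s)}r+\frac{F(s)-G(s)^2}\e\,,\qquad\pa_s\Theta=2(n-1)\,G(s)\Big(\frac1r-\frac1{\rho(s)}\Big)-\mathfrak e(s)\,.
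\]
For $s\in(\s,1-\s)$, $\pa_s\Theta$ has the sign of $\zeta(r)-s$. The other levels are controlled by \eqref{deep}, which holds for $\zeta$ as well. Comparing $u$ with $\zeta$, we get
\begin{equation}\label{DR}
\D\le\RR+C\,(\s+\e^2\,\I)\,.
\end{equation}

We shall use Allard's strong constancy lemma in the following form (see \cite{Al2} and \cite[Section 4]{DDG}). {\it Let $\Omega\subset\R^k$ be open and let $a_j\ge0$ be bounded in $L^1(\Omega)$. If $\nabla a_j=\Div X_j+b_j$, with $X_j\to0$ in $L^1(\Omega)$ and $b_j$ bounded in $L^1(\Omega)$, then $\{a_j\}$ is precompact in $L^1_{\rm loc}(\Omega)$.}

\begin{proof}[Proof of Theorem \ref{thm local}]
Suppose that the theorem fails for every choice of $\e_0$ and $\eta_0$. Then there is a sequence of admissible functions, whose index we omit, with
\[
\e\to0\,,\qquad\D+\I\to0\,,\qquad\I+\sqrt\s={\rm o}(\D)\,.
\]
Fix a smooth non-increasing function $k_0$ with bounded support, constant near $0$, and with $k_0'(R)<0$. We place the origin at a maximum point of $x_0\mapsto\int k_0(|x-x_0|)\,\Gamma(u)\,dx$, so that
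\begin{equation}\label{center}
\int k_0'(r)\,\hat x\,\Gamma(u)=0\,.
\end{equation}
By Theorem $\Psi$-(iii), $\Gamma(u)\to1_{B_R}$ in $L^1$. Since $\AC(u)\to2\,\ci$, we also have $\mu\to2\,\H^{n-1}\llcorner\pa B_R$, with convergence of the total masses. Hence $\mathcal L\to0$ and, integrating \eqref{square}, $\RR\to0$. We set
\[
N=\RR+\mathcal L\,.
\]
Then $N\to0$, and $\I+\sqrt\s={\rm o}(N)$ by \eqref{DR}. By \eqref{deep}, the set where $u\notin(\s,1-\s)$ has energy ${\rm o}(N)$. We will reach a contradiction by proving that $\mathcal L={\rm o}(N)$ and $\RR={\rm o}(N)$.

\step{Step one, reduction to a thin annulus} On $\{\xi>0\}$ we have $|p|\ge(1+c\sqrt\e)\,G(u)$, so that $|w|^2/\e\ge c\,\e\,e$. Hence
\begin{equation}\label{xiR}
\mu(\{\xi>0\})\ls N/\e\,,
\end{equation}
and by \eqref{bad} the points of $\M$ that are not good have energy ${\rm o}(N)$.

Fix a small $d>0$. Eventually $\mu(\R^n\setminus A_{d/4})\le C(d)\,\mathcal L\to0$, so by \eqref{mono} there are no good points outside $A_{d/2}$. Then \eqref{tail} gives $\mu(\R^n\setminus A_d)={\rm o}(N)$.

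Where $|u-1_{B_R}|\le1/2$ we have $|\Phi(u)-1_{B_R}|\ls W(u)$. The rest of $\R^n\setminus A_d$ has measure at most $C\mu(\R^n\setminus A_d)$, by the coarea formula and the relative isoperimetric inequality in each of the two components of $\R^n\setminus A_d$. By a diagonal argument and Fubini's theorem, we can therefore let $d\to0$ so slowly that $\e+\sup|\rho-R|={\rm o}(d)$ and, with $A=A_d$,
\begin{equation}\label{far}
\int_{\R^n\setminus A}\big(e+|\Phi(u)-1_{B_R}|\big)+\int_{\pa A}\big(e+|\Phi(u)-1_{B_R}|\big)\,d\H^{n-1}={\rm o}(N)\,.
\end{equation}
By \eqref{decay} we can assume the same for $\zeta$. Notice that $|H|\le2d$ on $A$.

From now on $x=r\theta$, and integrals in $dr$ are over $(R-d,R+d)$. We write $\varpi$ for any function of $\theta\in\SS^{n-1}$ with $\|\varpi\|_{L^1}={\rm o}(N)$.

\step{Step two, the height function} Let
\[
a(\theta)=\int\frac{|w|^2}\e\,r^{n-1}\,dr\,,\qquad h(\theta)=\frac1{\Gamma(1)}\int\big(\Gamma(u)-\Gamma(\zeta)\big)\,dr\,.
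\]
Then $\|a\|_{L^1}\le N$ and $|h|\ls d$, while $\int e\,dr\ls1+a$ by \eqref{square}.

Let $k$ be smooth and let $|Z'|\ls\sqrt W$. We integrate $k(r)\,Z(u)$ by parts, and write the primitive $\bar k$ of $k$ as $\bar k(r)=\bar k(\rho(u))-(k(R)+{\rm O}(d))\,H$. The term $\bar k(\rho(u))\,\pa_rZ(u)$ is an exact derivative. Doing the same for $\zeta$ and using \eqref{far}, we obtain
\begin{equation}\label{ray}
\int k\,\big(Z(u)-Z(\zeta)\big)\,dr=\int\big(k(R)+{\rm O}(d)\big)\,H\,\pa_rZ(u)\,dr+\varpi\,.
\end{equation}
Here $\varpi$ is bounded, and the ${\rm O}(d)$-term is absent if $k=1$. We claim that
\begin{equation}\label{Hh}
\int_A(H+h)^2\,d\mu={\rm o}(N)\,.
\end{equation}

Call a ray exceptional if $a(\theta)\ge c_0$, for a small universal $c_0$, or if $|u-1_{B_R}|>1/4$ at one of its ends. Exceptional rays have measure ${\rm O}(N)$, so they contribute ${\rm O}(d^2N)$ to \eqref{Hh}.

On any other ray there is $r_0$ with $u(r_0\theta)=1/2$. Since $|w|^2/\e\ge4\,(\pa_r\Gamma(u))_+$, we have $u\le3/4$ for $r>r_0$ and $u\ge1/4$ for $r<r_0$. Set $\widetilde H=H-H(r_0\theta)$. For $r>r_0$ we have $\Gamma(u)\ls G(u)^2$, and thus
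\[
-\int_{r>r_0}\widetilde H^2\,\pa_r\Gamma(u)\,dr\le2\int_{r>r_0}\Gamma(u)\,|\widetilde H|\,|\pa_rH|\,dr\ls\int G(u)\,|\widetilde H|\,|w|\,dr+\s^2\,.
\]
The same bound holds for $r<r_0$, by using $\Gamma(1)-\Gamma(u)$ in place of $\Gamma(u)$. By \eqref{square} and Young's inequality, $\int\widetilde H^2e\,dr\ls d^2a+\s^2$. Moreover, \eqref{ray} with $k=1$ and $Z=\Gamma$ gives $|h+H(r_0\theta)|^2\ls\int\widetilde H^2e\,dr+\varpi$. This proves \eqref{Hh}.

Since $\int e\,dr\ge c$ on non-exceptional rays, \eqref{Hh} and \eqref{far} imply
\begin{equation}\label{Lh}
\|h\|_{L^2}^2\ls N\,,\qquad\mathcal L\ls\|h\|_{L^2}^2+{\rm o}(N)\,.
\end{equation}
By \eqref{Hh}, both sides of \eqref{ray} are equal to
\begin{equation}\label{ray2}
k(R)\,\big(Z(1)-Z(0)\big)\,h+{\rm o}(\sqrt N)\qquad\mbox{in }L^1(\SS^{n-1})\,.
\end{equation}
Finally, as $p_\tau=w_\tau$, we have $|\nabla h|\ls\int G(u)\,|w|/\e\,dr\ls\sqrt a+a$. So $h|h|/N$ is bounded in $W^{1,1}(\SS^{n-1})$, and along a subsequence $h/\sqrt N\to h_\infty$ strongly in $L^2(\SS^{n-1})$.

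\step{Step three, $\mathcal L={\rm o}(N)$} Let $\widetilde T=((|p|^2+G(u)^2)\,\Id-2\,p\otimes p)/\e$. By \eqref{divT} and \eqref{G},
\[
\Div\widetilde T=\Big(f+(\l-\Lambda)V'(u)+\frac{2(n-1)\,G(u)}{\rho(u)}+\mathfrak e(u)\Big)\nabla u\,.
\]
By \eqref{far}, for every Lipschitz vector field $X$ we thus have
\begin{equation}\label{inner}
\int_A\widetilde T:\nabla X+\Big(f+(\l-\Lambda)V'(u)+\frac{2(n-1)\,G(u)}{\rho(u)}\Big)X\cdot\nabla u={\rm o}(N)\,\|X\|_{L^\infty(A)}\,.
\end{equation}
For $X=\chi\,\hat x$, and by \eqref{square}, this becomes
\begin{equation}\label{radial}
\begin{split}
&\int_A\frac{(|p|^2+G^2)\,\pa_r\chi-2\,p_r\,p\cdot\nabla\chi}\e-2(n-1)\int_A\frac{\chi\,H\,\pa_r\Gamma(u)}{r\,\rho(u)}\\
&\qquad+(\l-\Lambda)\int_A\chi\,\pa_rV(u)+\int_Af\,\chi\,\pa_ru={\rm O}(N)\,\|\chi\|_{L^\infty(A)}\,.
\end{split}
\end{equation}
Take $\chi=\phi(\theta)$ with $\phi$ smooth. Since $p_r=w_r-G$ and $p_\tau=w_\tau$, the first integral equals
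\[
2\int_A\nabla\Gamma(u)\cdot\nabla\chi+{\rm O}(N)=-2\int_{\SS^{n-1}}\Delta\phi\int r^{n-3}\big(\Gamma(u)-\Gamma(\zeta)\big)\,dr+{\rm O}(N)\,.
\]
The last integral in \eqref{radial} is ${\rm O}(\sqrt\I)={\rm o}(\sqrt N)$. By \eqref{ray2} we conclude that
\[
2\int_{\SS^{n-1}}h\,\big(\Delta\phi+(n-1)\,\phi\big)+R^2\,(\l-\Lambda)\Big(\int_{\SS^{n-1}}\phi+{\rm o}(1)\Big)={\rm o}(\sqrt N)\,.
\]
By \eqref{ray2} and \eqref{far}, the constraint $\V(u)=\V(\zeta)$ gives $\int h_\infty=0$, and \eqref{center} gives $\int\theta\,h_\infty=0$. Taking $\phi=1$ we find $\l-\Lambda={\rm o}(\sqrt N)$. Then $\Delta h_\infty+(n-1)\,h_\infty=0$, so $h_\infty$ is linear, and hence zero. By \eqref{Lh}, $\mathcal L={\rm o}(N)$.

\step{Step four, only flat reversed sheets can carry $\RR$} Let $q=p_r/G(u)$ and take $\chi=H$ in \eqref{radial}. On $\{\s<u<1-\s\}$ we have $\nabla H=-w/G$, as well as $|p|^2+G^2=|w|^2-2\,G\,p_r$ and $p\cdot w=|w|^2-G\,w_r$. Therefore
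\[
(|p|^2+G^2)\,\pa_rH-2\,p_r\,p\cdot\nabla H=-(1-q)\,|w|^2\,.
\]
By step three, all the other terms in \eqref{radial} are ${\rm o}(N)$. Thus
\begin{equation}\label{cacc}
\int_{A\cap\{\s<u<1-\s\}}(1-q)\,\frac{|w|^2}\e={\rm o}(N)\,.
\end{equation}
On $O=\{|p|>(1+\e^{1/4})\,G(u)\}$ we have $\xi\ge c\,\e^{1/4}|p|^2$, and so $(1+|q|)\,|w|^2\ls|p|^4/W(u)\ls\e^{-1/2}\xi^2/W(u)$. By \eqref{modica} and \eqref{xiR},
\[
\int_O(1+|q|)\,\frac{|w|^2}\e\ls\e^{3/2}\,\I+\e^{1/2}N={\rm o}(N)\,.
\]
Outside $O$ we have $1-q\ge-\e^{1/4}$. Hence \eqref{cacc} also holds with $|1-q|$ in place of $1-q$. Moreover, on $\{q>1/2\}\setminus O$ we have $|p_\tau|^2\ls(|1-q|+\e^{1/4})\,|w|^2$. In summary,
\begin{equation}\label{tilt}
\int_{A\cap\{q\le1/2\text{ or }q\ge2\}}\frac{|w|^2}\e+\int_A\frac{|p_\tau|^2}\e={\rm o}(N)\,.
\end{equation}

\step{Step five, $a/N$ is equi-integrable} Take $X=r\,Y(\theta)$ in \eqref{inner}, with $Y$ a tangent field on $\SS^{n-1}$. Then
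\[
\widetilde T:\nabla X=\Big(\frac{|w|^2}\e-2\,\pa_r\Gamma(u)\Big)\Div Y-\frac2\e\,p_\tau\cdot\nabla Y\,p_\tau\,.
\]
We integrate the term containing $\pa_r\Gamma(u)$ by parts, first in $r$ and then in $\theta$. Up to an error $\int\varpi\,\Div Y$, it becomes $-2(n-1)\int_AG(u)\,X\cdot\nabla u/r$. Since $X\cdot\nabla u=X\cdot w/\e$, the terms of \eqref{inner} that do not involve $\nabla Y$ add up to at most
\[
C\,\big(\sqrt\I+|\l-\Lambda|+\sqrt{\mathcal L}\,\big)\sqrt\RR\,\|Y\|_{L^\infty}+{\rm o}(N)\,\|Y\|_{L^\infty}={\rm o}(N)\,\|Y\|_{L^\infty}\,.
\]
Together with \eqref{tilt}, this shows that $\nabla a=\Div\varpi+\varpi$ on $\SS^{n-1}$, with tensor-valued and vector-valued errors $\varpi$. By the constancy lemma, applied in charts, $a/N$ is precompact in $L^1(\SS^{n-1})$, and thus equi-integrable.

\step{Step six, $\RR={\rm o}(N)$} By \eqref{G},
\[
\Div w=\frac{G'\,w_r}\e+(n-1)\,\frac{G\,H}{r\,\rho}-\frac{f+(\l-\Lambda)V'+\mathfrak e}2\,,\qquad{\rm curl}\,w=\frac{G'}\e\,w\wedge\hat x\,.
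\]
The div-curl estimate, with a fixed cut-off supported in $A_{R/2}$, gives $\e\int_A|\nabla w|^2\ls N$. Let
\[
b(\theta)=\int\frac{|w|^2}\e+\e\,|\nabla w|^2\,dr\,.
\]
Then $\|b\|_{L^1}\ls N$, and $\sup_r|w|^2\ls b(\theta)$ on each ray. For a small universal $c_1$, the set $\{b\ge c_1\}$ has measure ${\rm O}(N)$. By step five, it contributes ${\rm o}(N)$ to $\int a$.

On the remaining rays $|w|<G(u)$ on $\M$, so that $q<0$ on $\M$. Let $Z$ be Lipschitz on $[0,1]$, with $Z'=G$ outside $[\a,1-\a]$ and $|Z|\ls G^2$. Let $\psi=\min\{1,2q_+\}$. On $\{0<q<1/2\}$ we have $G\le|w|$ and $|\pa_rq|\ls|\nabla w|/G+1/\e$. Hence, on these rays,
\[
\int_{\{q\ge1/2\}}\frac{q\,G^2}\e\,dr\le\int\psi\,\pa_rZ(u)\,dr=\varpi-\int Z(u)\,\pa_r\psi\,dr\le\varpi+C\int_{\{q\le1/2\}}|w|\,|\nabla w|+\frac{|w|^2}\e\,dr\,.
\]
By \eqref{tilt}, the integral in $\theta$ of the right-hand side is ${\rm o}(N)$. On $\{1/2\le q\le2\}$ we have $w_r^2\ls q\,G^2$. Combining this with \eqref{tilt} and \eqref{far}, we find $\RR={\rm o}(N)$, which is the desired contradiction.
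\end{proof}

\section{Convergence to a single diffused ball (Proof of Theorem \ref{thm flow})}\label{section flow}

\begin{theorem}[Absence of bubbling]\label{thm no bubbling}
For every $\e>0$ and every $u_0$ as in Theorem DF, there is a sequence $t_j\to\infty$ along which Theorem DF-(ii) holds with $M=1$.
\end{theorem}

\begin{proof}
In this proof constants may depend on $\e$ and $u_0$. Choose $s_0,c_0>0$ such that $W''-\e\,\l_\e[u(t)]\,V''\ge c_0\,\e^2$ on $[0,s_0]$ for all $t$, and set $K(t)=\{u(t)\ge s_0\}$. By the maximum principle, every bubble $U_i$ has maximum larger than $s_0$. Assume that $M\ge2$ along all sequences.

\step{Step one, slow motion} By Theorem DF-(ii), ${\rm diam}\,K(t)\to\infty$. Also, there is $L$ such that, for large $t$, $u(t)<s_0/2$ outside the $L$-neighborhood of $K(t)$. Since $u(t)$ is bounded in $L^2$ and uniformly Lipschitz, we can assume that $K(t)$ contains no segment of length $L$. By Theorem DF-(i), $\|\pa_tu(t)\|_{L^\infty}\to0$. Hence, for $t'>t$ and as $t\to\infty$, $K(t')$ lies in the $(L+{\rm o}(1)(t'-t))$-neighborhood of $K(t)$.

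Let $A$ be a large constant, to be fixed below. We can choose $t_0$ as large as we wish so that, setting $d={\rm diam}\,K(t_0)$ and placing the origin in $K(t_0)$,
\[
{\rm diam}\,K(t)\ge d-1\quad\forall t\ge t_0\,,\qquad K(t)\subset B_{2d}\quad\forall t\in[t_0,t_0+Ad]\,.
\]

\step{Step two, moving planes} For $v\in\SS^{n-1}$ and $a\in[3d,5d]$, let $P=\{x\cdot v>a\}$. Let $x^*$ be the reflection of $x$ across $\pa P$, and set $z(x,t)=u(x^*,t)-u(x,t)$. Then $z=0$ on $\pa P$, and $\pa_tz-2\Delta z+\gamma\,z=0$ in $P$, where $|\gamma|\le C_1$. Moreover, $\gamma\ge c_0$ at the points outside $K(t)$ where $z<0$.

Let $t_1$ be the supremum of the times up to which, starting from $t_0$,
\begin{equation}\label{cont}
K(t)\subset B_{3d+L}\,,\qquad z(t)\ge0\mbox{ on }P\cap K(t)\mbox{ for all }v\mbox{ and }a\,.
\end{equation}
By step one, $t_1\ge t_0+Ad$. Suppose that $t_1<\infty$ and let $t\in[t_1,t_1+1]$, so that $K(t)\subset B_{4d}$. By the maximum principle, $z\ge-e^{-c_0(s-t_0)}$ in $P$ at all times $s\in[t_0,t_1]$. Therefore
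\begin{equation}\label{neg}
z\ge-C\,e^{-c_0(A-1)d}\qquad\mbox{on }P\times[t-d,t]\,.
\end{equation}

The cap $B_{3d+L}\cap\{x\cdot v>3d-2L-1\}$ has diameter ${\rm O}(\sqrt d)$, which is less than $d-1$. So there is $y\in K(t-d)$ with $y\cdot v\le3d-2L-1$. Its reflection $y^*$ lies in $P\cap B_{22d}$, at distance at least $1$ from $\pa P$ and more than $L$ from $K(t-d)$. Thus $z(t-d)\ge s_0/4$ on a ball of fixed radius around $y^*$.

Now $\pa_tz-2\Delta z+C_1z\ge-2\,C_1z_-$. We apply Duhamel's formula on $[t-d,t]$ with the Dirichlet heat kernel of $P$. For $x\in P\cap B_{6d}$, this kernel at time $d$ is at least $e^{-Cd}\,{\rm dist}(x,\pa P)$ near $y^*$. Its total mass at time $s$ is at most $C\,{\rm dist}(x,\pa P)/\sqrt s$. By \eqref{neg},
\[
z(x,t)\ge{\rm dist}(x,\pa P)\,\big(e^{-C_2d}-C\,e^{-c_0(A-1)d}\big)\,,\qquad\forall x\in P\cap B_{6d}\,,
\]
with $C_2$ independent of $A$. For $A$ large the right-hand side is non-negative. This gives the second condition in \eqref{cont} at time $t$.

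It also shows that $u(t)$ is non-increasing along rays for $3d\le|x|\le5d$. As $K(t)\subset B_{4d}$ contains no segment of length $L$, the first condition in \eqref{cont} holds too. Hence $t_1=\infty$, which contradicts ${\rm diam}\,K(t)\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm flow}]
{\it Step one, statement (i)}: Let $\D(t)=\D_\e(u(t))$ and $\I(t)=\I_\e(u(t))$. By Theorem \ref{thm loj}, $\D'\le-\D/C(\de)$. There is a universal $\de_*>0$ with $2\,\Psi(\e,1/2)-\Psi(\e,1)\ge2\de_*$ for $\e<\e_0$. After a time that depends only on $\de$ we have $\D\le\de_*$, and from then on $\D'\le-\D/C(\de_*)$. So $\D(t)\le C(\de)\,e^{-t/C}$. Next,
\[
\sqrt\e\,\|\pa_tu\|_{L^2}+\|\pa_t\Phi(u)\|_{L^1}\ls\sqrt\I\,,\qquad\int_t^\infty\sqrt\I\le\sum_{k\ge0}\sqrt{\D(t+k)}\le C(\de)\,e^{-t/C}\,.
\]
Hence $u(t)$ converges as $t\to\infty$, at the rate stated in \eqref{main}. The limit has unit volume and energy at most $\Psi(\e,1)$, so it is a translate of $\zeta_\e$. The $W^{2,p}$-estimate follows by interpolation with the bounds in Theorem DF-(i), with exponents that depend only on $n$.

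\step{Step two, statement (ii)} By Theorem \ref{thm no bubbling}, suitable translates of $u(t_j)$ converge in $W^{1,2}$ to a radially decreasing solution $U$ of \eqref{CMC}, with $\V(U)=1$ and $\ell>0$. It suffices to prove that $\e\ell<\nu_0$. In that case $U=\zeta_\e$ by Theorem $\Psi$-(ii), so $\D(t)\to0$, and step one applies from some time on.

If $\e\,\AC(u_0)<\nu_0$, this follows from \eqref{poho}, which gives $\ell\le\AC(u_0)$.

Now let $(W/V)'<0$. By scaling, it is enough to show that the radially decreasing solutions of \eqref{CMC} with $\e=1$ and $\ell\ge\nu_0$ that vanish at infinity have universally bounded volume. Suppose that $U_j$ are such solutions, with multipliers $\ell_j$ and with $\V(U_j)\to\infty$. Let $a_j\le\a$ be the largest number such that $\ell_jV'\le W'/2$ on $(0,a_j]$, and define $r_j$ by $U_j(r_j)=a_j$. For $r>r_j$, $U_j/a_j$ decays exponentially, uniformly in $j$. Therefore $r_j\to\infty$.

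Along a subsequence, $s\mapsto a_j^{-2}(W-\ell_jV)(a_js)$ converges in $C^1_{\rm loc}$ to a function $F_*$. If $\ell_j$ is bounded, $F_*$ is a rescaling of $W-\ell V$ for some $\ell\ge\nu_0$. Otherwise $F_*=c_1s^2-c_2s^{2n'}$ with $c_1,c_2>0$. In both cases $F_*$ has exactly one positive zero, this zero is simple, and $F_*<0$ beyond it.

The functions $U_j(r_j+\cdot)/a_j$ converge to a non-increasing solution of $2\,U_*''=F_*'(U_*)$ on $\R$, with $U_*(0)=1$ and $U_*(+\infty)=0$. Then $(U_*')^2=F_*(U_*)$, so $U_*$ is bounded and $U_*(-\infty)$ is a double zero of $F_*$. This is a contradiction.
\end{proof}

\section{The sharp interface limit (Proof of Theorem \ref{thm sharp})}\label{section sharp}

We fix $W=36\,s^2(1-s)^2$, so that universal constants depend only on $n$. We denote by $d_E$ the signed distance from $\pa E$, negative inside $E$.

Following \cite{Ju,JMOS}, a {\bf flat flow} starting from $E_0$ is an $L^1$-limit, along a sequence $h\to0^+$, of the maps $t\mapsto E_{\lfloor t/h\rfloor}$, where
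\[
E_{k+1}\quad\mbox{minimizes}\quad P(F)+\frac1h\int_Fd_{E_k}\quad\mbox{among sets with }|F|=1\,.
\]
Let $D_k=\int_{E_{k+1}\Delta E_k}|d_{E_k}|$, so that $P(E_{k+1})+D_k/h\le P(E_k)$. We use the following standard facts, valid in every dimension. For $k\ge1$, $E_k$ is bounded and $|\pa E_k|=0$. The volume constraint can be replaced by a penalization $\Lambda\,||F|-1|$ with $\Lambda$ large enough \cite[Section 2]{MPS}. Finally, by the density estimates at scale $\sqrt h$ (see \cite{Ju}, and \cite[Section 3]{MSS}), for $k\ge1$, $h$ small and $0<\ell\le\sqrt h/C$,
\begin{equation}\label{ATW}
\int_{\pa^*E_{k+1}}d_{E_k}^2\,d\H^{n-1}\le C\,D_k\,,\qquad|E_{k+1}\Delta E_k|\le C\Big(\ell+\frac{D_k}\ell\Big)\,,
\end{equation}
where $C$ depends only on $n$ and on an upper bound for $P(E_0)$.

\begin{proof}[Proof of Theorem \ref{thm sharp}]
{\it Step one, statement (i)}: By approximation we can assume that $E$ is smooth. Let $\ell=2\,\overline H_E$ and $W_\e=W+\e\,\ell\,(\Phi-V)=(1+{\rm O}(\e))\,W$. Let $\eta_\e'=-\sqrt{W_\e(\eta_\e)}$ with $\eta_\e(0)=1/2$. We set $u_\e=\eta_\e(d_E/\e)$ in a tubular neighborhood of $\pa E$, and join it to $1_E$ by a fixed cut-off, which creates only exponentially small errors. Near $\pa E$,
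\[
-2\,\e\,\Delta u_\e+\frac{W'(u_\e)}\e-\ell\,V'(u_\e)=\sqrt{W(u_\e)}\,\big(2\,\Delta d_E-\ell+{\rm O}(\e)\big)\,.
\]
The multiplier $\l_\e[u_\e]$ minimizes the $L^2$-norm of the left-hand side among all constants $\ell$. Therefore
\[
\limsup_{\e\to0^+}\I_\e(u_\e)\le4\int_{\pa E}|H_E-\overline H_E|^2\,d\H^{n-1}\,.
\]
Also $\AC(u_\e)\to2\,P(E)$ and $\V(u_\e)\to1$. We restore the unit volume by rescaling $x$ and $\e$ by a common factor, which tends to $1$, and we conclude by Theorem \ref{thm loj}.

\step{Step two, one step of the scheme} Let $E'=E_{k+1}$, whose boundary may be singular. We prove that
\begin{equation}\label{onestep}
P(E')-\ci\le C(\de)\int_{\pa^*E'}\frac{d_{E_k}^2}{h^2}\,d\H^{n-1}\,.
\end{equation}
Let $\phi=d_{E_k}/h+d_{E'}$. Then $E'$ is the unique minimizer of $P(F)+\int_F\phi+\Lambda\,||F|-1|$. Let $B$ be a ball containing $\overline{E'}$ and $\{\phi\le\Lambda+1\}$, and set $\tilde\phi=\min\{\phi,\sup_B\phi\}$. Consider
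\[
J_\e(u)=\AC(u)+2\int\tilde\phi\,V(u)\qquad\mbox{on }\{\V(u)=1\}\,.
\]
By Ekeland's principle in $L^2$, there is $u_\e$ with $J_\e(u_\e)\le\inf J_\e+\e$ and $J_\e(u_\e)\le J_\e(v)+\e\,\|v-u_\e\|_{L^2}$ for all competitors $v$. If we extend $W$ and $V$ to $\R$ by even reflections, the last inequality holds without the constraint $0\le v\le1$. So, for some $\ell\in\R$,
\[
\Big\|-2\,\e\,\Delta u_\e+\frac{W'(u_\e)}\e+(2\tilde\phi-\ell)\,V'(u_\e)\Big\|_{L^2}\le\e\,.
\]
Thus $u_\e\in W^{2,2}(\R^n)$ and $\I_\e(u_\e)\ls\int\tilde\phi^2\,d\mu_\e+\e$, where $\mu_\e$ is the energy measure of $u_\e$.

By the Modica--Mortola theorem, along a subsequence $u_\e\to1_F$ in $L^1_{\rm loc}$. Since $\tilde\phi\ge\Lambda+1$ outside $B$, and $P(F\cap B)\le P(F)$,
\[
P(E')+\int_{E'}\phi\ge\limsup_{\e\to0^+}\frac{J_\e(u_\e)}2\ge P(F\cap B)+\int_{F\cap B}\phi+(\Lambda+1)\,(1-|F\cap B|)\,.
\]
Hence $F=E'$ and $\AC(u_\e)\to2\,P(E')$. It follows that $\mu_\e\to2\,\H^{n-1}\llcorner\pa^*E'$, with convergence of the total masses. As $\tilde\phi=d_{E_k}/h$ on $\pa E'$, Theorem \ref{thm loj} gives \eqref{onestep}.

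\step{Step three, statement (ii)} Let $\D_k=P(E_k)-\ci$. By \eqref{onestep} and \eqref{ATW}, for $k\ge1$,
\[
\D_{k+1}\le C(\de)\,\frac{D_k}{h^2}\le C(\de)\,\frac{\D_k-\D_{k+1}}h\,.
\]
As in the proof of Theorem \ref{thm flow}, this gives $\D_k\le C(\de)\,e^{-kh/C}$. Given $s>0$, we sum the second inequality in \eqref{ATW} over the steps between times $s$ and $t\le s+1$, with $\ell=h\,e^{-s/2C}$. Letting $h\to0^+$ we get
\[
P(E(s))-\ci\le C(\de)\,e^{-s/C}\,,\qquad|E(t)\Delta E(s)|\le C(\de)\,e^{-s/2C}\,.
\]
So $E(t)$ converges exponentially in $L^1$ to a set with unit volume and perimeter at most $\ci$, that is, to a ball.
\end{proof}

\end{document}
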